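# Smaller spherical coverings and an exponentially better bound for X-raying bodies of constant width

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X_n^w$ and $I_n^w$ be the largest X-ray number and the largest illumination number of a convex body of constant width in $\mathbb R^n$. They satisfy $X_n^w\le I_n^w\le 2X_n^w$. Let $w_n$ be the least size of an origin-symmetric subset of $S^{n-1}$ with covering radius at most $\arccos\sqrt{(n-1)/(2n)}$.

**Known results.** Bezdek and Kiss [BK] proved $X_n^w\le w_n/2$. Bondarenko, Prymak and Radchenko [BPR] bounded $w_n$ for $5\le n\le15$ by computer. In high dimensions the best bound I know of is Schramm's [S], from 1988:
$$I_n^w\le(\sqrt{3/2}+o(1))^n,\qquad \sqrt{3/2}=1.2247\ldots$$
Exponential lower bounds are due to Arman, Bondarenko and Prymak [ABP] and, with base about $1.047$, to Glazyrin [G].

**New results.** We improve the main theorem of [BPR] in every dimension from 9 to 15, and we lower Schramm's exponential base. The proofs need no computer.

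**Theorem 1.** The following upper bounds hold.

| $n$ | 9 | 10 | 11 | 12 | 13 | 14 | 15 |
|---|---|---|---|---|---|---|---|
| $w_n$, [BPR] | 470 | 692 | 2024 | 3832 | 7074 | 11132 | 16442 |
| $w_n$, **new** | **400** | **644** | **1252** | **3174** | **5046** | **8584** | **16302** |
| $X_n^w$, [BPR] | 235 | 346 | 1012 | 1916 | 3537 | 5566 | 8221 |
| $X_n^w$, **new** | **200** | **322** | **626** | **1432** | **1994** | **2750** | **3763** |

We do not improve the bounds for $5\le n\le8$.

**Theorem 2.** For all sufficiently large $n$,
$$X_n^w\le I_n^w\le1.18^n .$$

Let $\sigma$ be the uniform probability measure on $S^{n-1}$. For $A\subset S^{n-1}$ put
$$A^+=\{u\in S^{n-1}:\langle u,a\rangle>0\text{ for all }a\in A\}.$$
All diameters are Euclidean. Theorem 2 follows from the next estimate.

**Theorem 3.** There is $\kappa<1.18$ such that, for all sufficiently large $n$ and every $A\subset S^{n-1}$ of diameter at most 1,
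$$\sigma\{u:\langle u,a\rangle\ge10^{-5}\text{ for all }a\in A\}\ge\kappa^{-n}.$$

This is nearly sharp. Hall, Prymak and Sujsuntinukul [HPS, Theorem 1.1 and its construction, at width $2\pi/3$] give sets of diameter 1 with
$$\sigma(A^+)\le(4-2\sqrt2+o(1))^{-n},\qquad 4-2\sqrt2=1.1715\ldots$$
Their lower bound at this width is Schramm's. Theorem 3 therefore narrows the range for the optimal base from $[1.1715,\,1.2248]$ to $[1.1715,\,1.18]$.

By the standard reduction in [S], Theorem 2 also bounds the Borsuk number by $1.18^n$ for large $n$. The classical base there is also $\sqrt{3/2}$ [S, BL]. Two online notes, cited as items 7 and 8 in [ABPR], have titles announcing improvements for Borsuk's problem. I have not been able to consult them, so I make no comparison with them and claim no priority for this corollary.

## 2. Schramm's reduction

The following argument is from [S].

**Lemma 4.** Let $\delta,p>0$. Suppose $\sigma(A^+)\ge p$ for every nonempty compact $A\subset S^{n-1}$ of diameter at most $1+\delta$. Then
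$$I_n^w\le\left\lceil\frac{n\ln(1+2/\delta)}{p}\right\rceil,\qquad X_n^w\le\left\lceil\frac{n\ln(1+2/\delta)}{2p}\right\rceil .$$

*Proof.* Let $W$ have constant width 1. A direction $u$ illuminates $x\in\partial W$ exactly when $\langle u,a\rangle>0$ for all inner unit normals $a$ at $x$. Constant width gives $x+a\in W$. Hence normals $a,a'$ at $x,x'$ satisfy $|a-a'|\le1+|x-x'|$.

Take a maximal $\delta/2$-separated subset of $\partial W$. The open balls of radius $\delta/4$ about its points are disjoint, and their union has diameter at most $1+\delta/2$. By the isodiametric inequality there are at most $(1+2/\delta)^n$ of them. So $\partial W$ is covered by at most that many pieces of diameter at most $\delta$.

For each piece, the closure $A$ of its set of inner unit normals has diameter at most $1+\delta$. Directions in $A^+$ illuminate the piece, and directions in the disjoint union $A^+\cup(-A^+)$ X-ray it. Choose independent uniform directions and apply the union bound, using $(1-q)^k<e^{-qk}$ with $q=p$ or $q=2p$. ∎

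## 3. Proofs of Theorems 2 and 3

We encode the diameters of $A$ by an even Lipschitz map. We then use that map to move most of a Gaussian measure into the cone over $A^+$ with little loss of volume.

Diameter at most 1 means $\langle a,b\rangle\ge\frac12$ for all $a,b\in A$. By Zorn's lemma we may assume that $A$ is a maximal subset of $S^{n-1}$ with this property. In particular $A$ is compact. Throughout, $g\sim N(0,I/n)$, and all error terms are uniform in $A$.

### Step 1. A typical direction is close to a diameter

Put
$$M=\{a-a':a,a'\in A,\ |a-a'|=1\},\qquad h(u)=\max_{a\in A}\langle u,a\rangle .$$

**Claim.** If $|u|=1$ and $h(u)=h(-u)$, then $u\in M$.

Write $h=h(u)$. Since $0\le h(u)+h(-u)\le1$, we have $0\le h\le\frac12$. Choose a maximizer $a\in A$ and write $u=ha+\sqrt{1-h^2}\,\nu$, where $\nu\perp a$ is a unit vector.

Let $Z$ be the set of unit vectors $\tau\perp a$ with $\frac12a+\frac{\sqrt3}2\tau\in A$. It is compact and its pairwise inner products are at least $\frac13$. So the convex cone it generates (taken to be $\{0\}$ if $Z$ is empty) is closed.

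Suppose $-\nu$ is not in this cone. Separation gives $\xi\perp a$ with $\langle\xi,\nu\rangle>0$ and $\langle\xi,\tau\rangle\ge0$ for all $\tau\in Z$. If $Z$ is nonempty, we add to $\xi$ a small multiple of an element of $Z$ to make the latter inequalities strict. Thus $\langle\xi,b\rangle>0$ whenever $b\in A$ and $\langle a,b\rangle=\frac12$.

By compactness, for small $\varepsilon>0$ the point $a_\varepsilon=(a+\varepsilon\xi)/|a+\varepsilon\xi|$ has inner product at least $\frac12$ with every point of $A$. By maximality $a_\varepsilon\in A$. But $\langle u,a_\varepsilon\rangle>h$ for small $\varepsilon$, a contradiction.

Hence $-\nu=\sum\lambda_i\tau_i$ with $\tau_i\in Z$ and $\lambda_i\ge0$, and the triangle inequality gives $\sum\lambda_i\ge1$. For $b\in A$ we have $\sqrt3\langle b,\tau_i\rangle\ge1-\langle a,b\rangle\ge0$. Therefore
$$\sqrt3\langle b,-\nu\rangle\ge1-\langle a,b\rangle .$$
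By maximality, $a'=\frac12a-\frac{\sqrt3}2\nu\in A$. Now
$$h\ge\langle-u,a'\rangle=-\tfrac h2+\tfrac{\sqrt3}2\sqrt{1-h^2}$$
forces $h=\frac12$. Then $u=a-a'$, which proves the claim.

Let $\Delta(x)=\operatorname{dist}(x,M)$. The subsets $\{h(u)\ge h(-u)\}$ and $\{h(u)\le h(-u)\}$ of the sphere each have measure at least $\frac12$. By Lévy's concentration inequality, a uniform point has mean squared geodesic distance $O(1/n)$ from each of them. By the claim, every arc from one set to the other meets $M$. Since also $\mathbb E(|g|-1)^2=O(1/n)$, we obtain
$$\mathbb E\,\Delta(g)^2=O(1/n).\tag{1}$$

### Step 2. An even Lipschitz map

If $a,a',b,b'\in A$ and $|a-a'|=|b-b'|=1$, then
$$|(a+a')-(b+b')|^2-|(a-a')-(b-b')|^2=4\bigl(1-\langle a,b'\rangle-\langle a',b\rangle\bigr)\le0 .$$
So $S(a-a')=a+a'$ defines an even 1-Lipschitz map on $M=-M$. (This is Minty's change of variables for monotone relations.) Extend it by Kirszbraun's theorem, and replace the extension by $\frac12(S(x)+S(-x))$. This gives an even 1-Lipschitz map $S:\mathbb R^n\to\mathbb R^n$.

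For $u\in M$ we have $|S(u)|=\sqrt3$ and $u+S(u)\in2A$. Consequently, for all $x\in\mathbb R^n$ and $b\in A$,
$$\langle b,x+S(x)\rangle\ge1-2\Delta(x),\qquad \bigl||S(x)|-\sqrt3\bigr|\le\Delta(x).\tag{2}$$

Let $m=\mathbb ES(g)$ and $V=\mathbb E|S(g)-m|^2$. Since $S$ is even, its Hermite expansion has the form $S=m+S_2+S_4+\cdots$. The standard Dirichlet form identity gives
$$\sum_kk\,\mathbb E|S_k(g)|^2=\frac1n\,\mathbb E\|DS(g)\|_{HS}^2\le1 .$$
Together with (1) and (2), this yields
$$0\le V\le\tfrac12,\qquad |m|^2=3-V+o(1).\tag{3}$$

### Step 3. A map into the dual cone

Choose parameters according to the value of $V$:

| $V$ | $\rho$ | $\alpha$ | $\beta$ | $N$ |
|---|---|---|---|---|
| $[0,\,0.4]$ | 0.93 | 1.42 | 0.17 | 0.7509 |
| $(0.4,\,0.5]$ | 0.90 | 1.39 | 0.16 | 0.7225 |

Let $P_\rho f(x)=\mathbb Ef(\rho x+\sqrt{1-\rho^2}\,g)$ be the Ornstein–Uhlenbeck operator. It multiplies the Hermite component of degree $k$ by $\rho^k$. Define
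$$F(x)=\rho x+P_\rho S(x),\qquad T(x)=\alpha x+\beta\,(S(x)-m)+\sqrt{N-\beta^2V}\,\frac m{|m|}.$$
Applying $P_\rho$ to (2) gives $\langle b,F(x)\rangle\ge1-2P_\rho\Delta(x)$. Hence
$$\langle b,T(x)\rangle\ge1-2P_\rho\Delta(x)-|F(x)-T(x)|\qquad\text{for all }b\in A.\tag{4}$$

By orthogonality of Hermite components, $\mathbb E|T(g)|^2=\alpha^2+N$. Since $2\beta\le\rho^2$, we have $|\rho^k-\beta|\le\rho^2-\beta$ for $k\ge2$. So (3) gives $\mathbb E|F(g)-T(g)|^2\le\Phi(V)+o(1)$, where
$$\Phi(V)=(\alpha-\rho)^2+(\rho^2-\beta)^2V+\left(\sqrt{3-V}-\sqrt{N-\beta^2V}\right)^2 .$$

For each row of parameters, $\Phi$ is an affine function minus twice the geometric mean of two positive affine functions. It is therefore convex. At the endpoints:

- in the first row, $\Phi(0)<0.9893$ and $\Phi(0.4)<0.99967$;
- in the second row, $\Phi(0.4)<0.99969$ and $\Phi(0.5)<0.9971$.

Thus $\Phi(V)<0.9997$ in all cases.

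The functions $|x|$, $|T(x)|$ and $|F(x)-T(x)|$ have bounded Lipschitz constants. By the Gaussian Poincaré inequality their variances are $O(1/n)$. Also $\mathbb EP_\rho\Delta(g)=o(1)$ by (1).

Fix a small $\varepsilon>0$. By (4), with probability $1-o(1)$ the point $x=g$ satisfies
$$|x|^2\ge1-\varepsilon,\qquad |T(x)|^2\le\alpha^2+N+\varepsilon<4,\qquad \min_{b\in A}\langle b,T(x)\rangle\ge2\cdot10^{-5}.\tag{5}$$

### Step 4. Volume

Let $\Omega$ be the set of $x$ such that both $x$ and $-x$ satisfy (5). For large $n$ we have $\mathbb P(g\in\Omega)\ge\frac12$. On $\Omega$ the density of $g$ is at most $(n/2\pi)^{n/2}e^{-n(1-\varepsilon)/2}$. The unit ball $B^n$ has volume at most $(2\pi e/n)^{n/2}$. Therefore
$$\operatorname{vol}\Omega\ge\tfrac12e^{-\varepsilon n/2}\operatorname{vol}B^n .$$

The map $T$ is Lipschitz, and it is injective because $\alpha>\beta$. For almost every $x$, the matrix $J=DS(x)$ exists, $\|J\|\le1$, and $DS(-x)=-J$. Hence
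$$|\det DT(x)|\,|\det DT(-x)|=|\det(\alpha^2I-\beta^2J^2)|\ge(\alpha^2-\beta^2)^n .$$
Since $\Omega=-\Omega$, the area formula and the AM–GM inequality give
$$\operatorname{vol}T(\Omega)\ge(\alpha^2-\beta^2)^{n/2}\operatorname{vol}\Omega .$$

Let $U$ be the set of directions in Theorem 3. By (5), $T(\Omega)$ lies in the cone over $U$ and in the ball of radius $\sqrt{\alpha^2+N+\varepsilon}$ about the origin. Thus
$$\sigma(U)\ge\frac12\left(\frac{e^{-\varepsilon}(\alpha^2-\beta^2)}{\alpha^2+N+\varepsilon}\right)^{n/2}.$$
For the two rows, $(\alpha^2+N)/(\alpha^2-\beta^2)$ equals $27673/19875$ and $26546/19065$. Both are strictly less than $1.3924=1.18^2$. Taking $\varepsilon$ small proves Theorem 3. ∎

### Proof of Theorem 2

Let $\delta=10^{-6}$, let $A\subset S^{n-1}$ have diameter at most $1+\delta$, and fix $a_0\in A$. Every $a\in A$ has $\langle a,a_0\rangle>\frac13$, so $|a+3\delta a_0|\ge1+\delta$.

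The map $x\mapsto x/|x|$ is $(1+\delta)^{-1}$-Lipschitz on $\{|x|\ge1+\delta\}$. So the points $(a+3\delta a_0)/|a+3\delta a_0|$ form a set of diameter at most 1. Each lies within $6\delta<10^{-5}$ of the corresponding $a$. Theorem 3 therefore gives $\sigma(A^+)\ge\kappa^{-n}$.

By Lemma 4, $I_n^w=O(n\kappa^n)$, which is at most $1.18^n$ for large $n$. ∎

## 4. The bounds on $w_n$

### 4.1. The constructions

The *weight* of a vector in $\{\pm1\}^n$ is its number of negative entries. Let $E_r$ be the set of vectors in $\{0,\pm1\}^n$ with exactly $r$ nonzero entries. Split the coordinates into two parts of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Let $E_r'\subset E_r$ consist of the vectors supported in a single part.

Take the following vectors and normalize them. (Weights spaced three apart already appear in [BPR] for $n=11,15$.)

| $n$ | sign vectors $C\subset\{\pm1\}^n$ | sparse vectors | total |
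|---|---|---|---|
| 9 | first eight entries have product 1 | $E_2$ | $256+144$ |
| 10 | weights $0,2,5,8,10$, and $\pm Q$ | $E_2$ | $464+180$ |
| 11 | weights $1,2,4,7,9,10$ | $E_2,E_3'$ | $792+460$ |
| 12 | weights $0,1,3,6,9,11,12$ | $E_1,E_3$ | $1390+1784$ |
| 13 | weights $0,2,5,8,11,13$ | $E_1,E_3$ | $2732+2314$ |
| 14 | weights $1,2,4,7,10,12,13$ | $E_1,E_3$ | $5644+2940$ |
| 15 | weights $0,1,3,6,9,12,14,15$ | $E_1,E_3,E_4'$ | $10952+5350$ |

Here $Q$ consists of the 60 vectors whose negative positions form a translate, modulo 10, of one of
$$0123,\quad0246,\quad0369,\quad0145,\quad0235,\quad0156,\quad0257 .$$
Every triple lies in two of these quadruples. Indeed, the family is invariant under translations and reflections. Up to these symmetries the triples, each followed by two completing points, are
$$012\,(3,9),\quad 013\,(2,8),\quad 014\,(5,7),\quad 015\,(4,6),$$
$$024\,(6,8),\quad 025\,(3,7),\quad 026\,(4,8),\quad 036\,(7,9).$$

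All seven configurations are origin-symmetric. Let $x$ have inner product at most 1 with every normalized vector of the configuration. By scaling, as in the polarity criterion of [BPR], it suffices to prove
$$|x|^2\le\frac{2n}{n-1}.\tag{6}$$

### 4.2. Linear constraints

Let $y_1\ge\dots\ge y_n$ be the absolute values of the coordinates of $x$. Put
$$L=\sqrt n,\qquad \Sigma=\sum_iy_i,\qquad u=y_{n-1},\qquad z=y_n .$$
Let $r=2$ for $n\le11$ and $r=3$ for $n\ge12$. The sparse vectors give $y_1+\dots+y_r\le\sqrt r$, and also $y_1\le1$ when $n\ge12$. The pigeonhole principle, applied to the two parts, gives
$$y_3+y_4+y_5\le\sqrt3\quad(n=11),\qquad y_4+y_5+y_6+y_7\le2\quad(n=15).\tag{7}$$

For $n\ge10$, the set $C$ contains all vectors whose weight lies in a certain residue class modulo 3. So any sign vector can be moved into $C$ by changing signs only within two prescribed positions.

Moreover, every sign vector outside $C$ has at least $j$ neighbours in $C$ at Hamming distance 1, where $j=5$ for $n=10,11$ and $j=3$ for $n\ge12$. To read this off the table, note that a vector of weight $i$ has $i$ neighbours of weight $i-1$ and $n-i$ of weight $i+1$. For $n=10$ and $i=3,7$, two further neighbours come from $\pm Q$.

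Applying both facts to a sign vector of $x$ gives
$$\Sigma\le L+2\min(y_j,\,u+z),\qquad\text{and hence}\qquad y_1+\dots+y_{n-4}\le L.\tag{8}$$
For $n=9$, changing at most the sign of the smallest of the first eight coordinates gives $\Sigma\le L+2u$.

### 4.3. Quadratic bounds

For $k\le n-1$ put $t=y_k$ and
$$R_k(s)=\sum_{i<k}(y_i-t)(y_i-s).$$
Since $(y_i-t)(y_i-u)\le0$ for $k\le i\le n-1$,
$$|x|^2\le R_k(u)+(t+u)(\Sigma-z)-(n-1)tu+z^2.\tag{9}$$

Let $n\ge10$ and $k\le j$, and substitute $\Sigma\le L+2\min(t,u+z)$. As a function of $z\in[0,u]$, the result increases for $z\le t-u$ and decreases afterwards. Hence $|x|^2\le G(u)$, where
$$G(s)=R_k(s)+(t+s)(L+2s+v)-(n-1)ts+v^2,\qquad v=\min(s,t-s).$$
The function $G$ is convex on $[0,t/2]$ and on $[t/2,t]$. So $|x|^2$ is at most the largest of
$$\begin{aligned}G(0)&=R_k(0)+Lt,\\ G(t/2)&=R_k(t/2)+\tfrac32Lt-\tfrac{n-6}2t^2,\\ G(t)&=R_k(t)+2Lt-(n-5)t^2.\end{aligned}\tag{10}$$

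For $n=9$, (9) gives $|x|^2\le R_k(u)+(t+u)(L+2u)-8tu$. This is convex in $u\in[0,t]$, so only the first and last expressions in (10) are needed.

Now put $b=y_r\le1/\sqrt r$ and $e=\sqrt r-rb$, so that $\sum_{i<r}(y_i-b)\le e$. For $0\le s\le b$ it follows that
$$R_r(s)\le e(e+b-s).\tag{11}$$
If $r=3$ and $b\le(\sqrt3-1)/2$, then $(y_1,y_2)$ is weakly majorized by $(1,\sqrt3-1-b)$. In that range we use instead
$$R_3(s)\le(1-b)(1-s)+(\sqrt3-1-2b)(\sqrt3-1-b-s).\tag{12}$$

Finally, let $t=y_{2r+1}$, $0\le s\le t$ and $H\ge y_1+\dots+y_{2r}$. Writing $y_i-s=(y_i-b)+(b-s)$ gives
$$R_{2r+1}(s)\le e(e+b-t)+(b-s)(H-2rt).\tag{13}$$

### 4.4. The main range

Take $k=r$, so that $t=b$. Substituting (11) or (12) into (10) gives explicit quadratics in $b$. Their maxima, rounded up, are as follows.

| $n$ | range | $G(0)$ | $G(t/2)$ | $G(t)$ | $2n/(n-1)\ge$ |
|---|---|---|---|---|---|
| 9 | all $b$ | 2.122 | not needed | 2.243 | 2.250 |
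| 10 | $b\le0.58$ | 2.047 | 2.217 | 2.112 | 2.222 |
| 11 | $b\le0.58$ | 2.136 | 2.183 | 2.120 | 2.200 |
| 12 | all $b$ | 2.001 | 2.018 | 2.001 | 2.181 |
| 13 | all $b$ | 2.082 | 2.029 | 1.970 | 2.166 |
| 14 | $b\le0.5$ | 2.041 | 2.037 | 1.944 | 2.153 |
| 15 | $b\le0.5$ | 2.107 | 2.042 | 1.933 | 2.142 |

This proves (6) in the listed ranges.

### 4.5. The case $n=10,11$ and $b>0.58$

Take $k=5$ and $t=y_5$. Suppose first that $t>0.58$. Then $n=10$ by (7). By (8), $0\le y_6\le L-2.9$ and
$$|x|^2\le(L-2.32-y_6)^2+4(0.58)^2+5y_6^2<2.06 .$$

Now let $t\le0.58$. In both dimensions $y_1+\dots+y_5\le\sqrt{10}$. For $n=10$ this follows from (8), and for $n=11$ from (7) and $\sqrt2+\sqrt3<\sqrt{10}$. Also $y_1+\dots+y_4\le\sqrt2+2b$. So (13) applies with
$$H=\tfrac15(\sqrt2+2b)+\tfrac45(\sqrt{10}-t).$$
The resulting bounds for (10) are convex in $b$, so it suffices to take $b\in\{0.58,1/\sqrt2\}$. They are then quadratics in $t$, with the following maxima on $[0,0.58]$, rounded up.

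| $n$ | $b$ | $G(0)$ | $G(t/2)$ | $G(t)$ |
|---|---|---|---|---|
| 10 | $0.58$ | 2.050 | 2.219 | 2.051 |
| 10 | $1/\sqrt2$ | 2.189 | 2.209 | 2.189 |
| 11 | $0.58$ | 2.140 | 2.185 | 2.042 |
| 11 | $1/\sqrt2$ | 2.189 | 2.192 | 2.194 |

Again (6) holds.

### 4.6. The case $n=14,15$ and $b>0.5$

With $k=3$, (10) and (11) give $G(0)\le2.237$ and $G(b/2),G(b)\le1.92$. If $u\ge0.09$, then $2u/b>0.31$, and piecewise convexity gives
$$|x|^2\le0.69\cdot2.237+0.31\cdot1.92<2.14 .$$

Now let $u\le0.09$, and take $k=7$ and $t=y_7$. Using $\Sigma\le L+2u+2z$ and $z\le u$ in (9), together with (13), we get
$$|x|^2\le e(e+b-t)+(b-u)(H-6t)+(t+u)(L+4u)-ntu.\tag{14}$$

- For $n=14$, take $H=\sqrt3+3b$. By (8), $t\le L/7<t_*:=0.535$.
- For $n=15$, (7) allows $H=\sqrt3+\frac12(3b+2-t)$ and gives $t\le t_*:=0.5$.

The right side of (14) is convex in each of $b,t,u$ separately. Its maximum on $[\frac12,\frac1{\sqrt3}]\times[0,t_*]\times[0,0.09]$ is therefore attained at a corner. The corner values, rounded up, are:

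| $n$ | $b$ | $(t,u)=(0,0)$ | $(t_*,0)$ | $(0,0.09)$ | $(t_*,0.09)$ |
|---|---|---|---|---|---|
| 14 | $1/2$ | 1.786 | 2.059 | 1.865 | 1.945 |
| 14 | $1/\sqrt3$ | 2.000 | 2.149 | 2.058 | 2.014 |
| 15 | $1/2$ | 1.911 | 2.107 | 1.979 | 1.972 |
| 15 | $1/\sqrt3$ | 2.078 | 2.138 | 2.135 | 1.993 |

This completes the proof of (6), and hence of all the bounds on $w_n$. ∎

## 5. The X-ray bounds in Theorem 1

For $n\le11$, use $X_n^w\le w_n/2$. For $12\le n\le15$, we use Schramm's cap estimate with its constants kept exact.

Let $A\subset S^{n-1}$ be nonempty and compact, with diameter at most $d=1.02$. Let $v$ be the point of $\operatorname{conv}A$ nearest the origin. It is nonzero because inner products in $A$ are positive. It lies in a supporting hyperplane, so it is a convex combination $\sum\lambda_ia_i$ of at most $n$ points of $A$. Hence
$$|v|^2\ge1-\frac{d^2}2\Bigl(1-\sum\lambda_i^2\Bigr)\ge c^2,\qquad c:=\sqrt{1-\frac{d^2(n-1)}{2n}},$$
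and $\langle a,v/|v|\rangle\ge c$ for all $a\in A$.

Write a standard Gaussian vector as $\xi v/|v|+\zeta$ with $\zeta\perp v$, and let $h$ be the support function of $A$. Then $h(\pm\zeta)\ge0$ and $h(\zeta)+h(-\zeta)\le d|\zeta|$. The direction of the Gaussian vector lies in $A^+$ whenever $\xi>h(-\zeta)/c$.

The Gaussian tail function is convex and decreasing on $[0,\infty)$. Averaging over $\pm\zeta$ therefore gives
$$\sigma(A^+)\ge p:=\mathbb P\bigl(\xi>d|\zeta|/(2c)\bigr).$$

Put $\ell=(n-1)/2$ and $q=4c^2/(4c^2+d^2)$. The ratio $|\zeta|^2/(\xi^2+|\zeta|^2)$ has the $\mathrm{Beta}(\ell,\frac12)$ distribution. By Jensen's inequality,
$$2p=\frac1{B(\ell,\frac12)}\int_0^q\frac{s^{\ell-1}}{\sqrt{1-s}}\,ds\ \ge\ \frac{q^\ell}{\ell\,B(\ell,\frac12)}\left(1-\frac{\ell q}{\ell+1}\right)^{-1/2}.$$
For $n=12,13,14,15$, the right side exceeds $0.0387,\ 0.0301,\ 0.0235,\ 0.0184$ respectively.

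Lemma 4 with $\delta=0.02$ gives $X_n^w\le\lceil n\ln101/(2p)\rceil$. This is at most $1432,\ 1994,\ 2750,\ 3763$ respectively, which completes the proof of Theorem 1. ∎
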